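\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bc}{\mathbf c}
\newcommand{\bk}{\mathbf k}
\newcommand{\bm}{\mathbf m}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title{The Fourth Moment in the Sphere Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of integer points in a three-dimensional ball of radius $R$ is conjectured to differ from the volume by $O(R^{1+\eps})$. This has long been known in mean square. We prove it in the mean fourth power, for every rational ellipsoid and uniformly in the centre. For Diophantine centres we also show that all moments of order less than four of the normalized remainder converge.
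\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{sec:intro}

Lattice points in spheres have been counted since Gauss related them to class numbers. Let $r_3(n)$ be the number of representations of $n$ as a sum of three squares. The \emph{sphere problem} asks for the size of
$$
P(x):=\sum_{0\le n\le x}r_3(n)-\frac{4\pi}{3}x^{3/2}.
$$
The conjectured answer is $P(x)\ll x^{1/2+\eps}$, and by a theorem of Szeg\H{o} \cite{Sz} the $\eps$ cannot be omitted. Building on work of Chamizo and Iwaniec \cite{CI}, Heath-Brown \cite{HB} obtained the exponent $21/32$. See \cite{BK} for recent work on the pointwise problem.

The conjecture holds in mean square. Jarn\'{\i}k \cite{Ja} proved in 1940 that, for some $C>0$,
\begin{equation}\label{jarnik}
\int_0^XP(x)^2\,dx\sim CX^2\log X.
\end{equation}
For the circle problem one can go well past the second moment; for instance, Tsang \cite{Ts} evaluated the third and fourth. For the sphere, to our knowledge, no moment of order greater than two has been bounded with the conjectured exponent. Combining \eqref{jarnik} with a bound $P(x)\ll x^{\vartheta}$ gives $X^{2+2\vartheta+\eps}$ for the fourth moment. This is $X^{53/16+\eps}$ with Heath-Brown's exponent, and it reaches the expected $X^{3+\eps}$ only if the whole conjecture is assumed.

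Here we prove the expected bound unconditionally. The argument is not special to the centred sphere. Let $Q(\bx)=\bx^tM\bx$ be a positive definite ternary quadratic form, let $\bc\in\R^3$, and set
$$
E(R):=\#\{\bm\in\Z^3: Q(\bm-\bc)\le R^2\}-\frac{4\pi R^3}{3\sqrt{\det M}}.
$$

\begin{theorem}\label{thm:main}
If $Q$ has rational coefficients, then for all $\eps>0$ and $T\ge1$,
$$
\int_0^TE(R)^4\,dR\ll_{Q,\eps}T^{5+\eps},
$$
uniformly in $\bc\in\R^3$.
\end{theorem}

For the sphere this determines the exponent of each moment between the second and the fourth.

\begin{corollary}\label{cor:sphere}
For fixed $2\le p\le4$ we have, as $X\to\infty$,
$$
\int_0^X|P(x)|^p\,dx=X^{1+p/2+o(1)}.
$$
Moreover, for $V\ge1$, the number of positive integers $n\le X$ with $|P(n)|>V\sqrt X$ is $O_\eps(X^{1+\eps}V^{-4})$.
\end{corollary}

Call $\bc$ \emph{Diophantine} if there is $\kappa>0$ such that $|q\bc-\bm|\gg q^{-\kappa}$ for all integers $q\ge1$ and all $\bm\in\Z^3$. Almost every $\bc$ is Diophantine, and so is every $\bc$ with an irrational algebraic coordinate. For such centres we obtain asymptotic formulas.

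\begin{theorem}\label{thm:dioph}
Suppose that $Q$ has rational coefficients and that $\bc$ is Diophantine. For $1\le p<4$ the limits
$$
\lim_{T\to\infty}\frac1T\int_1^T\Big|\frac{E(R)}R\Big|^pdR
\qquad\text{and}\qquad
\lim_{T\to\infty}\frac1T\int_1^T\Big(\frac{E(R)}R\Big)^3dR
$$
exist and are finite. The first is positive.
\end{theorem}

\begin{remark}
We do not prove an asymptotic formula for the fourth moment. For the centred sphere, \eqref{jarnik} gives $\int_0^XP(x)^4\,dx\gg X^3\log^2X$. The exponent in Theorem \ref{thm:main} is therefore sharp and the $\eps$ cannot be dropped, but the order of magnitude beyond the exponent is not determined here.
\end{remark}

\begin{remark}
Gauss showed that $r_3(n)=24H(n)$ for $n\equiv3\pmod 8$, where $H(n)$ is the Hurwitz class number of discriminant $-n$. Applied to the sphere with $\bc=(\frac12,\frac12,\frac12)$, Theorem \ref{thm:main} thus gives
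$$
\int_0^X\Big(\sum_{\substack{n\le x\\ n\equiv3\ (\mathrm{mod}\ 8)}}H(n)-\frac{\pi}{144}x^{3/2}\Big)^4dx\ll_\eps X^{3+\eps}.
$$
\end{remark}

For $R\asymp T$, Poisson summation expresses $E(R)$ through sums of $r(n)e(R\sqrt n)$ over ranges $n\asymp N$ with $N$ up to about $T^2$. Here $e(x):=e^{2\pi ix}$, and the $r(n)$ are the coefficients of a theta function of weight $3/2$. A direct expansion of the fourth power succeeds only for $N\le T^{2/3}$. For larger $N$ we subtract from the theta function an Eisenstein series truncated at the denominator $A=N^{3/4}T^{-1/2}$. The coefficients of the truncated series are built from periodic functions, to which Poisson summation applies a second time. The coefficients of the difference are small in mean square. The estimate for the first part requires $A^2T\le N^{3/2}$, and the estimate for the second requires $A^2T\ge N^{3/2}$, so our choice of $A$ satisfies both.

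Section \ref{sec:eis} contains the approximation by a truncated Eisenstein series, and Section \ref{sec:mean} the two mean value estimates. The results above are deduced in Section \ref{sec:proofs}. Section \ref{sec:other} compares them with the literature.

\section{An Eisenstein series approximation for the theta function}\label{sec:eis}

Multiplying $Q$ by a constant only rescales $R$. We may therefore assume that $M^{-1}$ has integer entries. Put $Q^*(\bk):=\bk^tM^{-1}\bk$ and $D:=\det M^{-1}$. Implied constants may depend on $Q$ and $\eps$, but until Section \ref{sec:dioph} they do not depend on $\bc$. The value of $\eps>0$ may change from line to line.

For $z$ in the upper half-plane let
$$
\theta(z):=\sum_{n\ge0}r(n)e(nz),\qquad
r(n):=\sum_{\substack{\bk\in\Z^3\\ Q^*(\bk)=n}}e(\bk\cdot\bc).
$$
The numbers $r(n)$ are real. Completing squares, fixing one variable, and applying the divisor bound for definite binary forms, we get
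\begin{equation}\label{rbound}
r(n)\ll n^{1/2+\eps}\qquad(n\ge1).
\end{equation}

For $q\ge1$, $(a,q)=1$ and $\bm\in\Z^3$ we need the Gauss sums
$$
G(a,q;\bm):=q^{-3}\sum_{\bx\bmod q}e\Big(\frac{aQ^*(\bx)+\bm\cdot\bx}{q}\Big).
$$
Squaring out shows that $|G|^2$ is at most $q^{-3}$ times the number of $\bx\bmod q$ with $2M^{-1}\bx\equiv0\pmod q$. That number is at most $8D$, so
\begin{equation}\label{gauss}
G(a,q;\bm)\ll q^{-3/2}.
\end{equation}
We have $e(aQ^*(\bk)/q)=\sum_{\bm\bmod q}G(a,q;\bm)e(-\bm\cdot\bk/q)$. Inserting this in $\theta$ and applying Poisson summation in $\bk$ gives the transformation law
\begin{equation}\label{transf}
\theta\Big(\frac aq+\zeta\Big)=\frac{(-2i\zeta)^{-3/2}}{\sqrt D}\sum_{\bm\in\Z^3}G(a,q;\bm)\,e\Big(-\frac{Q(\bc-\bm/q)}{4\zeta}\Big).
\end{equation}

For each $q$ choose $\bm_q\in\Z^3$ with $|q\bc-\bm_q|_\infty\le\frac12$, and put
$$
\xi_q:=Q(\bc-\bm_q/q)^{1/2}\ll1.
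$$
Let $\Phi_{a,q}(z)$ be the term $\bm=\bm_q$ on the right of \eqref{transf}, with $\zeta=z-a/q$. By \eqref{gauss},
\begin{equation}\label{phibound}
\Phi_{a,q}(z)\ll|qz-a|^{-3/2}.
\end{equation}
For $A\ge1$ the truncated Eisenstein series
$$
\theta_A(z):=\sum_{1\le q\le A}\ \sum_{\substack{a\in\Z\\ (a,q)=1}}\Phi_{a,q}(z)
$$
therefore converges absolutely.

We compute its Fourier expansion. Write $\sinc y:=(\sin y)/y$, with $\sinc0:=1$. A Gaussian integral over $\R^3$ in polar coordinates reads
$$
(-2i\zeta)^{-3/2}e\Big(-\frac{\xi^2}{4\zeta}\Big)=\int_0^\infty2\pi\sqrt u\,\sinc(2\pi\xi\sqrt u)\,e(u\zeta)\,du.
$$
The integrand, extended by zero to $u\le0$, is continuous and decays exponentially. Its Fourier transform at $v$ is $O((1+|v|)^{-3/2})$. Poisson summation over each residue class $a\bmod q$ is thus valid, and gives
$$
\theta_A(z)=\sum_{n\ge1}\sqrt n\,s_A(n)e(nz),
$$
where
\begin{align}
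s_A(n)&:=\frac{2\pi}{\sqrt D}\sum_{q\le A}S_q(n;\bm_q)\sinc(2\pi\xi_q\sqrt n),\label{sA}\\
S_q(n;\bm)&:=\sum_{\substack{a\bmod q\\ (a,q)=1}}G(a,q;\bm)\,e\Big(-\frac{an}q\Big).\label{Sq}
\end{align}

\begin{theorem}\label{thm:approx}
Let $N\ge1$ and $1\le A\le\sqrt N$. For every $n$ we have
\begin{equation}\label{sup}
\sum_{q\le A}|S_q(n;\bm_q)|\ll N^\eps.
\end{equation}
Furthermore,
\begin{equation}\label{ltwo}
\sum_{N\le n\le4N}\Big|\frac{r(n)}{\sqrt n}-s_A(n)\Big|^2\ll\frac NA.
\end{equation}
\end{theorem}

\begin{proof}
For coprime $q_1,q_2$ the Chinese remainder theorem gives
$$
S_{q_1q_2}(n;\bm)=S_{q_1}(n;\overline{q_2}\bm)\,S_{q_2}(n;\overline{q_1}\bm),
$$
where bars denote inverses. For a prime $\ell\nmid2D$, completing the square gives
$$
G(a,\ell;\bm)=u_\ell\,\ell^{-3/2}\Big(\frac a\ell\Big)e\Big(\frac{b\overline a}\ell\Big),
$$
where $|u_\ell|=1$ and $b\in\Z$ are independent of $a$. So $u_\ell^{-1}\ell^{3/2}S_\ell(n;\bm)$ is a Sali\'e sum, a quadratic Gauss sum, or zero. In each case its modulus is at most $2\sqrt\ell$ (see \cite[Lemma 12.4]{IK} for Sali\'e sums). Hence $|S_\ell(n;\bm)|\le2/\ell$.

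Write $q=q_1q_2$, where $q_1$ is the product of the primes $\ell\nmid2D$ that divide $q$ exactly once. Using \eqref{gauss} for $q_2$, we get $S_q(n;\bm)\ll\tau(q_1)q_1^{-1}q_2^{-1/2}$, where $\tau$ is the divisor function. Now $q_2$ is a squarefull number times a divisor of $2D$, and there are $O(\sqrt y)$ such numbers up to $y$. The sum in \eqref{sup} is therefore $O(\log^32A)$.

For \eqref{ltwo}, let $z=x+i/N$ with $0\le x\le1$. By Dirichlet's theorem there are coprime $a_0,q_0$ with $1\le q_0\le\sqrt N$ and $|q_0x-a_0|\le N^{-1/2}$. Then
$$
Y:=N^{-1}|q_0z-a_0|^{-2}\ge\tfrac12.
$$
The term of index $\bm$ in \eqref{transf} at $a_0/q_0$ is
$$
\ll(NY)^{3/4}\exp\big(-\tfrac\pi2YQ(q_0\bc-\bm)\big).
$$
Also $|q_0\bc-\bm|_\infty\ge\frac12|\bm-\bm_{q_0}|_\infty$. Summing over $\bm\ne\bm_{q_0}$ yields
\begin{equation}\label{oneterm}
\theta(z)=\Phi_{a_0,q_0}(z)+O(N^{3/4}).
\end{equation}

Next we bound the terms of $\theta_A$ with $a/q\ne a_0/q_0$. The imaginary part of $(qz-a)\overline{(q_0z-a_0)}$ is then a nonzero integer multiple of $1/N$, so $|qz-a|\ge(2N)^{-1/2}$. For $y>0$, at most $1+4Ay$ coprime pairs satisfy $1\le q\le A$ and $|qx-a|\le y$. To see this, order the points $(q,a)$ by slope. Consecutive points form with the origin triangles of area at least $\frac12$, and these have disjoint interiors and lie in a parallelogram of area $2Ay$. By \eqref{phibound} and a summation over dyadic $y\gg N^{-1/2}$, the terms in question contribute
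$$
\ll\sum_yy^{-3/2}(1+Ay)\ll N^{3/4}+AN^{1/4}\ll N^{3/4}.
$$

Together with \eqref{oneterm}, this shows that $\theta(z)-\theta_A(z)$ is $O(N^{3/4})$ if $q_0\le A$, and $O(N^{3/4}+|q_0z-a_0|^{-3/2})$ otherwise. For each $q_0$ there are $O(q_0)$ possible values of $a_0$. Thus
$$
\int_0^1|\theta(z)-\theta_A(z)|^2dx\ll N^{3/2}+\sum_{q>A}\frac1{q^2}\int_\R\frac{dy}{|y+i/N|^3}\ll\frac{N^2}A.
$$
By Parseval's identity the left side is at least
$$
\sum_{n\ge1}|r(n)-\sqrt n\,s_A(n)|^2e^{-4\pi n/N},
$$
and \eqref{ltwo} follows.
\end{proof}

\section{Mean values of exponential sums}\label{sec:mean}

We use the notation
$$
\|F\|_{p,T}:=\Big(\frac1T\int_T^{2T}|F(t)|^p\,dt\Big)^{1/p},\qquad
\widehat F(v):=\int_\R F(t)e(-tv)\,dt.
$$
The kernel $K(t):=\max(2-|t|,0)$ satisfies $K\ge1$ on $[-1,1]$ and
$$
0\le\widehat K(v)=\Big(\frac{\sin2\pi v}{\pi v}\Big)^2\ll\min(1,v^{-2}).
$$

We rely on the following result of Robert and Sargos \cite[Theorem 2]{RS}.

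\begin{theorem}[Robert--Sargos]\label{thm:RS}
Fix a real number $\nu\ne0,1$. For an integer $L\ge2$ and $\Delta>0$, the number of integer quadruples with $L<m_1,m_2,m_3,m_4\le2L$ and
$$
|m_1^\nu+m_2^\nu-m_3^\nu-m_4^\nu|\le\Delta L^\nu
$$
is $O_{\nu,\eps}(L^{2+\eps}+\Delta L^{4+\eps})$.
\end{theorem}

It implies that, for real $L,Y>0$ and $|b_m|\le1$,
\begin{equation}\label{RSmean}
\frac1Y\int_0^Y\Big|\sum_{L/16\le m\le4L}b_me(ym^\nu)\Big|^4dy\ll L^\eps\Big(L^2+\frac{L^{4-\nu}}Y\Big).
\end{equation}
Indeed, split the sum into $O(1)$ dyadic ranges, insert $K(y/Y)$, and expand the fourth power. For each range the result is $\ll\sum_{j\ge0}4^{-j}\mathcal N_j$, where $\mathcal N_j$ counts the quadruples with $|m_1^\nu+m_2^\nu-m_3^\nu-m_4^\nu|\le2^j/Y$. For bounded $L$ the estimate is trivial.

\subsection{Periodic coefficients}

A \emph{weight} is a smooth function supported in $[\frac14,16]$ whose derivatives of orders $0,1,2,3$ are $O(1)$.

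\begin{lemma}\label{lem:periodic}
Let $N,U\ge1$, and let $q$ be a positive integer with $q\le\sqrt N$ and $q^2U\le4N^{3/2}$. Let $w$ be a weight, let $g(n)=\sum_{a\bmod q}\gamma_ae(-an/q)$ with $|\gamma_a|\le1$, and put
$$
F(t):=\sum_ng(n)\,w(n/N)\,e(t\sqrt n).
$$
Then $\|F\|_{4,U}\ll N^\eps\sqrt{qN}$.
\end{lemma}

\begin{proof}
Put $W(u):=2uw(u^2)$ for $u>0$ and $W(u):=0$ otherwise. Then $W$ is supported in $[\frac12,4]$, and $\widehat W(v)\ll(1+|v|)^{-3}$. Extend $\gamma$ periodically. By Poisson summation,
\begin{equation}\label{poisson}
F(t)=\sum_{m\in\Z}\gamma_mI_m(t),\qquad
I_m(t):=N\int_\R W(u)\,e\Big(t\sqrt Nu-\frac{mN}qu^2\Big)du.
\end{equation}

Let $U\le t\le2U$ and $L:=qU/\sqrt N$. If $m\notin[L/16,4L]$, the derivative of the phase has modulus $\gg U\sqrt N+|m|N/q$ on $[\frac12,4]$, and the second derivative is the constant $-2mN/q$. Two integrations by parts give
$$
I_m(t)\ll N\big(U\sqrt N+|m|N/q\big)^{-2}.
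$$
These $m$ contribute $\ll U^{-2}+q/(U\sqrt N)\ll1$ in total.

For the other $m$ we use the Fourier transform of $e(-\mu u^2)$, which gives, for $\mu>0$ and real $y$,
$$
\int_\R W(u)e(yu-\mu u^2)\,du=\frac{e(-1/8)}{\sqrt{2\mu}}\int_\R\widehat W(v)\,e\Big(\frac{(y+v)^2}{4\mu}\Big)dv.
$$
It follows that
$$
F(t)=e(-1/8)\int_\R\widehat W(v)\,Z\Big(t+\frac v{\sqrt N}\Big)dv+O(1),
$$
where
$$
Z(s):=\sum_{L/16\le m\le4L}\gamma_m\sqrt{\frac{qN}{2m}}\;e\Big(\frac{qs^2}{4m}\Big).
$$
Trivially $Z\ll\sqrt{qNL}\le U^{1/2}N^{3/4}$, so the range $|v|>U\sqrt N/2$ contributes $O(1)$. In the remaining range the argument of $Z$ lies in $[U/2,3U]$. Substitute $y=qs^2/4$ and apply \eqref{RSmean} with $\nu=-1$ and $Y=3qU^2$. This gives
\begin{align*}
\frac1U\int_{U/2}^{3U}|Z(s)|^4ds&\ll N^\eps\Big(\frac{qN}L\Big)^2\Big(L^2+\frac{L^5}{qU^2}\Big)\\
&=N^\eps(qN)^2\Big(1+\frac{q^2U}{N^{3/2}}\Big)\ll N^\eps(qN)^2.
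\end{align*}
Minkowski's inequality in $v$ completes the proof.
\end{proof}

\subsection{Coefficients that are small in mean square}

Without the factor $\sigma^2$, the next estimate is the case $\nu=\frac12$ of \eqref{RSmean}. It is this factor that lets us pass $N=T^{2/3}$.

\begin{theorem}\label{thm:weighted}
Let $1\le T\le N^{3/2}$. Suppose that $|\beta_n|\le1$ for $N\le n\le4N$ and that $\sum_n|\beta_n|^2\le\sigma N$. Then
$$
\Big\|\sum_{N\le n\le4N}\beta_ne(t\sqrt n)\Big\|_{4,T}^4\ll N^{2+\eps}+\frac{\sigma^2N^{7/2}}T.
$$
\end{theorem}

\begin{proof}
We may assume that $N\ge4$. For a finitely supported sequence $f\ge0$ put $F_f(t):=\sum_nf(n)e(t\sqrt n)$. Given four such sequences, define
$$
J(f_1,f_2,f_3,f_4):=\frac1{2T}\int_\R K\Big(\frac t{2T}\Big)F_{f_1}F_{f_2}\overline{F_{f_3}F_{f_4}}\,dt.
$$
This equals
$$
\sum_{n_1,\dots,n_4}f_1(n_1)\cdots f_4(n_4)\,\widehat K\big(2T(\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}-\sqrt{n_4})\big).
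$$
Since $\widehat K\ge0$, it is nondecreasing in each $f_i$.

Fix a weight $w_0\ge0$ equal to $1$ on $[1,4]$. Put $\omega(n):=w_0(n/N)$ and $b(n):=|\beta_n|^2$, with $b(n)=0$ outside $[N,4N]$. Then $b\le\omega$, and
$$
2|\beta_{n_1}\beta_{n_2}\beta_{n_3}\beta_{n_4}|\le b(n_1)\omega(n_2)b(n_3)\omega(n_4)+\omega(n_1)b(n_2)\omega(n_3)b(n_4).
$$
Insert $K(t/2T)$ in the mean value to be estimated and expand. The two terms just displayed contribute equally, so the mean value is at most $2\mathcal J$, where
$$
\mathcal J:=J(b,\omega,b,\omega)=\frac1{2T}\int_\R K\Big(\frac t{2T}\Big)|F_b(t)|^2|F_\omega(t)|^2\,dt.
$$

For $|t|\le1$ apply \eqref{poisson} to $F_\omega$, with $q=1$. When $m\ne0$ the derivative of the phase has modulus at least $|m|N/2$. Hence
$$
F_\omega(t)\ll N(1+|t|\sqrt N)^{-2}+1,\qquad\int_{-1}^1|F_\omega(t)|^2dt\ll N^{3/2}.
$$
As $|F_b|\le\sigma N$, this range contributes $O(\sigma^2N^{7/2}/T)$ to $\mathcal J$.

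For $1\le|t|\le4T$ we use Lemma \ref{lem:periodic} with $q=1$ on dyadic intervals, together with $F_\omega(-t)=\overline{F_\omega(t)}$. This gives
$$
\frac1T\int_{1\le|t|\le4T}|F_\omega(t)|^4\,dt\ll N^{2+\eps}.
$$
By the Cauchy--Schwarz inequality, this range contributes
$$
\ll J(b,b,b,b)^{1/2}N^{1+\eps}\le\mathcal J^{1/2}N^{1+\eps},
$$
where the last step uses $b\le\omega$. Altogether
$$
\mathcal J\ll\sigma^2N^{7/2}T^{-1}+\mathcal J^{1/2}N^{1+\eps},
$$
which implies the theorem.
\end{proof}

\section{Application to lattice points}\label{sec:proofs}

Throughout this section $T$ is sufficiently large in terms of $Q$.

\subsection{The estimate for one dyadic range}

For $N\ge1$ and a weight $w$ supported in $[1,4]$, put
$$
B_{N,w}(t):=\frac1{\sqrt N}\sum_n\frac{r(n)}{\sqrt n}\,w(n/N)\,e(t\sqrt n).
$$

\begin{theorem}\label{thm:block}
We have $\|B_{N,w}\|_{4,T}\ll N^\eps(1+\sqrt N/T)^{1/4}$.
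\end{theorem}

\begin{proof}
If $T\ge N^{3/2}$, this follows from \eqref{rbound} and \eqref{RSmean} with $\nu=\frac12$, $L=N$ and $Y=2T$. Otherwise put
$$
A:=\min\big(N^{1/2},\,N^{3/4}T^{-1/2}\big)\ge1,
$$
and split $r(n)/\sqrt n$ into $s_A(n)$ and $r(n)/\sqrt n-s_A(n)$.

The second part is $O(N^\eps)$ by \eqref{rbound} and \eqref{sup}, and it satisfies \eqref{ltwo}. After dividing by a constant multiple of $N^\eps$, we may apply Theorem \ref{thm:weighted} with $\sigma\ll1/A$. The fourth power of the norm of this part of $B_{N,w}$ is thus
$$
\ll N^\eps\Big(1+\frac{N^{3/2}}{A^2T}\Big)\ll N^\eps\Big(1+\frac{\sqrt N}T\Big).
$$

In the first part we insert \eqref{sA} and write
$$
\sinc(2\pi\xi_q\sqrt n)=\frac12\int_{-1}^1e(v\xi_q\sqrt n)\,dv.
$$
The term of index $q$ becomes a constant multiple of
$$
\frac1{\sqrt N}\int_{-1}^1\sum_nS_q(n;\bm_q)\,w(n/N)\,e\big((t+v\xi_q)\sqrt n\big)\,dv.
$$
Since $\xi_q\ll1$, we have $t+v\xi_q\in[T/2,4T]$ for $t\in[T,2T]$. For $q\le A$ the hypotheses of Lemma \ref{lem:periodic} hold with each of $U=T/2$, $T$, $2T$. By \eqref{Sq} and \eqref{gauss}, the norm of this term is therefore
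$$
\ll N^{-1/2}q^{-3/2}N^\eps\sqrt{qN}=N^\eps/q.
$$
Summing over $q\le A$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:sphere}}

Fix a smooth radial function $\rho\ge0$ on $\R^3$ with integral $1$ and support in the unit ball. Write $\psi(|\mathbf y|)$ for its Fourier transform at $\mathbf y$. Then $\psi$ is real, $\psi(0)=1$, and all derivatives of $\psi$ decay rapidly. Let $0<\lambda\le1$ and $\delta:=\lambda/T$.

Let $f_R$ be the convolution of the indicator function of the ball of radius $R$ with $\delta^{-3}\rho(\cdot/\delta)$. That indicator function lies between $f_{R-\delta}$ and $f_{R+\delta}$. At a vector of length $y>0$, the Fourier transform of $f_R$ is
$$
\Big(\frac{\sin2\pi Ry}{2\pi^2y^3}-\frac{R\cos2\pi Ry}{\pi y^2}\Big)\psi(\delta y).
$$
Poisson summation therefore gives
$$
\sum_{\bm\in\Z^3}f_R\big(M^{1/2}(\bm-\bc)\big)=\frac{4\pi}3\sqrt D\,R^3+R\,\Sigma_\delta(R)+O\Big(\log\frac1\delta\Big),
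$$
where
$$
\Sigma_\delta(t):=-\frac{\sqrt D}\pi\sum_{n\ge1}\frac{r(n)}n\,\psi(\delta\sqrt n)\cos(2\pi t\sqrt n).
$$
Trivially $\Sigma_\delta\ll\sum_{\bk\ne0}|\bk|^{-2}(1+\delta|\bk|)^{-2}\ll1/\delta$. Hence, for $T\le R\le2T$,
\begin{equation}\label{sandwich}
\Sigma_\delta(R-\delta)-\mathcal E\le\frac{E(R)}R\le\Sigma_\delta(R+\delta)+\mathcal E,
\qquad\mathcal E\ll\lambda+\frac{\log(T/\lambda)}T.
\end{equation}

Fix a real smooth $\varphi$ supported in $[1,4]$ with $\sum_{j\in\Z}\varphi(u/2^j)=1$ for $u>0$. With $N$ running over $1,2,4,\dots$, we have
\begin{equation}\label{blocks}
\Sigma_\delta(t)=-\frac{\sqrt D}\pi\Big(r(1)\cos2\pi t+\sum_N\frac{\operatorname{Re}B_{N,w_N}(t)}{(1+\delta\sqrt N)^2}\Big),
\end{equation}
where
$$
w_N(u):=(1+\delta\sqrt N)^2\,u^{-1/2}\varphi(u)\,\psi(\delta\sqrt{Nu}).
$$
The $w_N$ are weights, uniformly in $N$ and $\delta$.

Now take $\lambda=1$. Theorem \ref{thm:block}, applied at $T/2$, $T$ and $2T$, gives
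$$
\|\Sigma_\delta(\cdot\pm\delta)\|_{4,T}\ll1+\sum_NN^\eps\big(1+\sqrt N/T\big)^{-7/4}\ll T^{2\eps}.
$$
By \eqref{sandwich} we get $\int_T^{2T}E(R)^4dR\ll T^{5+\eps}$. On a bounded range of $R$ we have $E(R)\ll1$ uniformly in $\bc$. A dyadic summation proves Theorem \ref{thm:main}.

For the centred sphere $P(x)=E(\sqrt x)$, so $\int_0^XP(x)^4dx\ll X^{3+\eps}$. This, \eqref{jarnik} and H\"older's inequality give the first part of Corollary \ref{cor:sphere}. For $n\le x<n+1$ we have $P(x)=P(n)+O(\sqrt n)$. So $\sum_{n\le X}P(n)^4\ll X^{3+\eps}$, which gives the second part. \qed

\subsection{Proof of Theorem \ref{thm:dioph}}\label{sec:dioph}

Implied constants may now depend on $\bc$ and $p$. The Diophantine condition gives $\xi_q\gg q^{-\kappa-1}$. Take $A=N^{1/(4\kappa+4)}$ in Theorem \ref{thm:approx}. For $q\le A$ and $n\ge N$ we have $\sinc(2\pi\xi_q\sqrt n)\ll N^{-1/4}$, so $s_A(n)\ll N^{-1/4+\eps}$. Therefore
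$$
\sum_{N\le n\le4N}\frac{r(n)^2}n\ll N^{1-1/(4\kappa+4)}.
$$
The numbers $\sqrt n$ in this range are spaced $\gg N^{-1/2}$ apart. Inserting $K(t/2T)$ and expanding the square, we obtain
$$
\|B_{N,w}\|_{2,T}^2\ll N^{-1/(4\kappa+4)}\big(1+\sqrt N/T\big).
$$
By Theorem \ref{thm:block} and H\"older's inequality, for each $1\le p<4$ there is $\eta>0$ with
\begin{equation}\label{decay}
\|B_{N,w}\|_{p,T}\ll N^{-\eta}\big(1+\sqrt N/T\big)^{1/2}.
\end{equation}

Let $\Sigma^{N_0}$ be the real trigonometric polynomial obtained from the right side of \eqref{blocks} by setting $\delta=0$ and keeping only $N\le N_0$. Fix $\lambda$ and $N_0$, and let $T\to\infty$. The part of $\Sigma_\delta(t\pm\delta)$ consisting of the first term and the terms $N\le N_0$ converges to $\Sigma^{N_0}(t)$, uniformly in $t$. By \eqref{decay}, the other terms have norm $O_\lambda(N_0^{-\eta})$. So \eqref{sandwich} gives
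$$
\limsup_{T\to\infty}\big\|E(t)/t-\Sigma^{N_0}(t)\big\|_{p,T}\le O(\lambda)+O_\lambda(N_0^{-\eta}).
$$
Let $N_0\to\infty$ and then $\lambda\to0$. After a dyadic summation we find
\begin{equation}\label{ap}
\lim_{N_0\to\infty}\ \limsup_{T\to\infty}\frac1T\int_1^T\Big|\frac{E(R)}R-\Sigma^{N_0}(R)\Big|^pdR=0.
\end{equation}

Every continuous function of a real trigonometric polynomial has a mean value. The first limit in the theorem therefore exists by \eqref{ap} and Minkowski's inequality. The second exists by the case $p=3$ of \eqref{ap} and H\"older's inequality.

It remains to prove positivity. By \eqref{ap}, the mean value of $R^{-1}E(R)\cos(2\pi R\sqrt n)$ is $-\sqrt D\,r(n)/(2\pi n)$. It thus suffices to find one $n\ge1$ with $r(n)\ne0$. If there were none, $\theta$ would be identically $1$. But $\bc\notin\Z^3$, so \eqref{transf} with $a=0$ and $q=1$ shows that $\theta(iy)\to0$ as $y\to0$. \qed

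\section{Relationship to earlier work}\label{sec:other}

The mean square \eqref{jarnik} has been studied further by Bleher and Dyson \cite{BD}, by Lau \cite{La}, and by Hulse, Kuan, Lowry-Duda and Walker \cite{HKLW}. Iosevich, Sawyer and Seeger \cite{ISS} proved mean square bounds for smooth convex bodies with nonvanishing curvature. Colzani, Gariboldi and Gigante \cite{CGG} estimated moments of order greater than two for such bodies, but with an additional average over the centre. Theorem \ref{thm:main} needs no such average.

Bleher and Bourgain \cite{BB} showed that the normalized remainder for a shifted ball has a limiting distribution under a Diophantine condition on the centre. The approximation by trigonometric polynomials in Section \ref{sec:dioph} is the standard approach to such results. What is new there is that it holds in every $p$th mean with $p<4$.

For the centred sphere, $s_A(n)$ is $2\pi$ times a partial sum of the singular series, and Bateman \cite{Ba} proved that the full series gives $r_3(n)/\sqrt n$ exactly. Theorem \ref{thm:approx} is a mean square substitute for this identity, proved by the classical circle method, which holds for all rational forms and all centres. The use of the arithmetic structure of $r_3(n)$ in the sphere problem is due to Chamizo and Iwaniec \cite{CI}, who worked with the class number formula and character sums; see also \cite{HB}.

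Finally, Robert and Sargos \cite{RS} prove Theorem \ref{thm:RS} by alternating positivity with van der Corput's transformation. Section \ref{sec:mean} uses the same two devices. The additions here are the factor $\sigma^2$ in Theorem \ref{thm:weighted}, and the choice of a truncation at which this estimate and Lemma \ref{lem:periodic} meet.

\begin{thebibliography}{99}

\bibitem{Ba} P. T. Bateman, \emph{On the representations of a number as the sum of three squares}, Trans. Amer. Math. Soc. \textbf{71} (1951), 70--101.

\bibitem{BK} C. Bellotti and B. Kerr, \emph{On the Gauss sphere problem}, arXiv:2610.29636.

\bibitem{BB} P. M. Bleher and J. Bourgain, \emph{Distribution of the error term for the number of lattice points inside a shifted ball}, Analytic Number Theory, Vol. 1, Progr. Math. \textbf{138}, Birkh\"auser, 1996, 141--153.

\bibitem{BD} P. M. Bleher and F. J. Dyson, \emph{Mean square limit for lattice points in a sphere}, Acta Arith. \textbf{68} (1994), 383--393.

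\bibitem{CI} F. Chamizo and H. Iwaniec, \emph{On the sphere problem}, Rev. Mat. Iberoamericana \textbf{11} (1995), 417--429.

\bibitem{CGG} L. Colzani, B. Gariboldi and G. Gigante, \emph{$L^p$ norms of the lattice point discrepancy}, J. Fourier Anal. Appl. \textbf{25} (2019), 2150--2195.

\bibitem{HB} D. R. Heath-Brown, \emph{Lattice points in the sphere}, Number Theory in Progress, Vol. 2, de Gruyter, 1999, 883--892.

\bibitem{HKLW} T. A. Hulse, C. I. Kuan, D. Lowry-Duda and A. Walker, \emph{Second moments in the generalized Gauss circle problem}, Forum Math. Sigma \textbf{6} (2018), e24.

\bibitem{ISS} A. Iosevich, E. Sawyer and A. Seeger, \emph{Mean square discrepancy bounds for the number of lattice points in large convex bodies}, J. Anal. Math. \textbf{87} (2002), 209--230.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

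\bibitem{Ja} V. Jarn\'{\i}k, \emph{\"Uber die Mittelwerts\"atze der Gitterpunktlehre. V}, \v{C}asopis P\v{e}st. Mat. Fys. \textbf{69} (1940), 148--174.

\bibitem{La} Y.-K. Lau, \emph{On the mean square formula of the error term for a class of arithmetical functions}, Monatsh. Math. \textbf{128} (1999), 111--129.

\bibitem{RS} O. Robert and P. Sargos, \emph{Three-dimensional exponential sums with monomials}, J. Reine Angew. Math. \textbf{591} (2006), 1--20.

\bibitem{Sz} G. Szeg\H{o}, \emph{Beitr\"age zur Theorie der Laguerreschen Polynome. II: Zahlentheoretische Anwendungen}, Math. Z. \textbf{25} (1926), 388--404.

\bibitem{Ts} K.-M. Tsang, \emph{Higher-power moments of $\Delta(x)$, $E(t)$ and $P(x)$}, Proc. London Math. Soc. (3) \textbf{65} (1992), 65--84.

\end{thebibliography}

\end{document}
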